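\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{parskip}

\setlist{itemsep=3pt}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{prop}{section}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\renewcommand{\SS}{\mathbf{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\begin{document}

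\title[Phase transitions, geodesic flow, rigidity]{Phase transitions on surfaces follow the geodesic flow exactly when the potential is sine-Gordon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that limits of sine-Gordon phase transitions on a closed surface are invariant under the geodesic flow. No index bound is needed, and the energy may grow at any rate $o(\eps^{-1})$. For every other double-well potential this fails, even with bounded energy and index.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian surface and let $W$ be a double-well potential (Definition \ref{defi:W}). A \emph{phase transition} with parameter $\eps>0$ is a critical point $u:M\to[-1,1]$ of
\[ E_\eps(u):=\int_M \big(\tfrac12\eps|\nabla u|^2+\eps^{-1}W(u)\big), \]
that is, a solution of $\eps^2\Delta u=W'(u)$. As $\eps\to0$, phase transitions of bounded energy concentrate along curves. There are two natural classes of limits:
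\begin{enumerate}
\item stationary geodesic networks, in which the unit tangents at each junction sum to zero when counted with multiplicity, and
\item unions of closed geodesics, in which every edge continues straight through every junction.
\end{enumerate}
The limit always lies in the first class \cite{HT,Guaraco,AA}. Mantoulidis \cite{Man} showed that phase transitions obey constraints which the limiting variational problem does not see (see also \cite{CG}), and he pointed to two other instances of such rigidity. One is the multiplicity one theorem of \cite{CM3d}, recently extended to dimensions up to seven in \cite{LLWWWW}. The other is a theorem of Chodosh--Mantoulidis \cite{CM}: for the sine-Gordon potential, limits with bounded energy and bounded Morse index lie in the second class.

In this paper we determine the cause of this last rigidity. It needs neither the index bound nor the boundedness of the energy. It is a property of the potential, and exactly one potential has it, up to scale.

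To allow unbounded energy we work on the unit tangent bundle $SM$. Let $\pm\tau$ be the unit tangents to the level sets of $u$, and define a measure $\mu_u$ on $SM$ by
\[ \int_{SM}\varphi\,d\mu_u:=\int_M \tfrac12\big(\varphi(x,\tau)+\varphi(x,-\tau)\big)\,\eps|\nabla u|^2 . \]
Put $\sigma:=\int_{-1}^1\sqrt{2W}$. If $\eps_i\to0$ and the energies of the $u_i$ are bounded, a weak limit of $\sigma^{-1}\mu_{u_i}$, viewed as a $1$-varifold, is called a \emph{limit interface}.

\begin{theo}\label{theo:main}
Let $W$ be a double-well potential.
\begin{enumerate}
\item[(a)] Suppose $W$ is sine-Gordon. Let $u_i$ be nonconstant phase transitions on a closed surface $(M,g)$, with
\begin{equation}\label{eq:dilute}
\eps_i\to0\quad\text{and}\quad \eps_iE_{\eps_i}(u_i)\to0 .
\end{equation}
Then every weak limit of the probability measures $\mu_{u_i}/\mu_{u_i}(SM)$ is invariant under the geodesic flow. If the energies are bounded, every limit interface is a finite union of closed geodesics with integer multiplicities.
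\item[(b)] Suppose $W$ is not sine-Gordon. Then there are a smooth metric on $\SS^2$ and phase transitions $u_i$ with $\eps_i\to0$, bounded energy and bounded Morse index, whose limit interface is not a union of closed geodesics. It consists of three geodesic loops of multiplicity one with a common vertex.
\end{enumerate}
\end{theo}

\begin{defi}\label{defi:W}
As in \cite{Man}, a \emph{double-well potential} is a smooth even function $W\geq0$ on $\RR$ that vanishes exactly at $\pm1$, has $W''(\pm1)>0$, and has $W'(t)/t$ increasing on $(0,1)$. It is \emph{sine-Gordon} if it agrees on $[-1,1]$ with a positive multiple of $1+\cos\pi t$.
\end{defi}

We note some consequences of Theorem \ref{theo:main}, and its limits:
\begin{enumerate}
\item The potential is sine-Gordon if and only if all limit interfaces on all closed surfaces are unions of closed geodesics. This is true with or without an index bound. In particular, the rigidity in \cite{CM} fails for $\frac14(1-t^2)^2$, and for potentials arbitrarily close to sine-Gordon.
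\item Together with the min-max theory of \cite{GG,Dey}, part (a) gives a new proof that the $p$-widths of a surface are sums of lengths of closed geodesics \cite{CM}. It uses neither the Liu--Wei classification \cite{LW} nor the Wang--Wei curvature estimates \cite{WW}. The widths do not depend on $W$, and we do not claim that the solutions in (b) come from min-max.
\item Every phase transition has $E_\eps(u)\leq C\eps^{-1}$, and \eqref{eq:dilute} cannot be relaxed to this bound. On the round sphere, zonal solutions of small amplitude bifurcate from $u\equiv0$ at $\eps^2l(l+1)=-W''(0)$. Their level sets are parallels, and their normalized measures spread over all latitudes as $l\to\infty$, so the limit is not invariant.
\end{enumerate}

The proofs draw on the following earlier ideas:
\begin{enumerate}
\item Part (a) is a nonlinear analog of the invariance of semiclassical measures. We prove it by passing the higher conservation laws of the sine-Gordon equation to the limit. That such laws force elastic scattering is a familiar principle in physics \cite{ZZ}, and generating them by a B\"acklund transformation is classical \cite{SK}. We transplant them to $SM$ with the operators of Guillemin--Kazhdan \cite{GK}.
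\item For (b) we glue three four-ended planar solutions along a large triangle. This is the construction of Kowalczyk--Liu--Pacard--Wei \cite{KLPW}, with linear theory modeled on \cite{dPKP}. Our task is to compute the exponentially small angle by which one side of the triangle bends. If the one-dimensional solution has an internal mode, that mode bends the side. If it has none, the angle is proportional to a reflection coefficient, as for the radiation pressure on kinks \cite{FLR}. The remaining case is reflectionless, and recovering sine-Gordon from it is classical \cite{KM,CL}.
\end{enumerate}

\section{A result for all potentials}

After rescaling $\eps$ we assume from now on that $W''(1)=1$. Let $H$ be the \emph{kink}, the odd increasing solution of $H'=\sqrt{2W(H)}$. Then $\sigma=\int H'^2$. For some $a>0$ we have $1-H(t)=ae^{-t}+O(e^{-2t})$ as $t\to\infty$, and this may be differentiated.

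Fix $n\geq2$ and let $\cJ:=\bigoplus_{l=0}^n(T^*M)^{\otimes l}$, with points $(x,u,p,\dots)$. For $(x,\nu)\in SM$ and $t\in\RR$, define the scaled jets of $u_i$ and the \emph{kink jets} by
\begin{align*}
j_i(x)&:=(x,u_i,\eps_i\nabla u_i,\dots,\eps_i^n\nabla^nu_i),\\
j(x,\nu,t)&:=(x,H(t),H'(t)\nu,\dots,H^{(n)}(t)\nu^{\otimes n}).
\end{align*}
Call a continuous $G:\cJ\to\CC$ \emph{admissible} if, on bounded sets, $|G|$ is at most a constant times the squared distance to the jets of the constants $\pm1$.

\begin{prop}\label{prop:kinks}
Let $W$ be any double-well potential. Let $u_i$ be nonconstant phase transitions satisfying \eqref{eq:dilute}, with energies $E_i$. Along a subsequence, there is a finite measure $m_0$ on $SM$ such that for every admissible $G$,
\begin{equation}\label{eq:kinks}
\lim_{i\to\infty}\frac1{\eps_iE_i}\int_MG(j_i)=\int_{SM}\int_\RR G(j(x,\nu,t))\,dt\,dm_0(x,\nu).
\end{equation}
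\end{prop}

\begin{proof}
The positive functions $1\pm u_i$ solve linear equations whose coefficients are smooth functions of $u_i$. The Harnack and Schauder estimates on $\eps_i$-balls give
\begin{equation}\label{eq:jets}
\eps_i^l|\nabla^lu_i|\leq C_l(1-|u_i|),\qquad l\geq1.
\end{equation}
Testing the equation with $u_i$ gives $-\int u_iW'(u_i)\leq2\eps_iE_i$. Since $1-|t|\leq C(W(t)-tW'(t))$ on $[-1,1]$,
\begin{equation}\label{eq:L1}
\int_M(1-|u_i|)\leq C\eps_iE_i .
\end{equation}
Let $m_i$ be the image of the area measure under $j_i$, divided by $\eps_iE_i$. By \eqref{eq:L1}, a subsequence converges to a Radon measure $m$ on $\{|u|<1\}\subset\cJ$. For admissible $G$, \eqref{eq:jets} and \eqref{eq:L1} give $\int_{\{|u|>1-b\}}|G|\,dm_i\leq Cb$. Hence $\int G\,dm_i\to\int G\,dm$.

We claim that $m$ is carried by kink jets. By rescaling, every point of $\supp m$ is the jet of an entire solution $U:\RR^2\to[-1,1]$. By Lemma \ref{lemm:modica}, the admissible function $G_0:=W(u)^2-\frac14|p|^4$ is nonnegative on $\supp m$ and vanishes there only at kink jets. Consider the tensors
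\[ T_i:=(\eps_i/E_i)^{1/2}\Big(\big(\tfrac12\eps_i|\nabla u_i|^2+\eps_i^{-1}W(u_i)\big)g-\eps_i\,du_i\otimes du_i\Big). \]
They are divergence free, and
\[ \|T_i\|_{L^2}\leq C,\qquad\|T_i\|_{L^1}\leq C(\eps_iE_i)^{1/2}\to0,\qquad\int_M\det T_i=\int G_0\,dm_i . \]
In local coordinates the two rows of $T_i$ tend to zero weakly in $L^2$, and their divergences are bounded in $L^2$. By the div-curl lemma \cite{Murat}, $\det T_i\to0$ in distributions. Thus $\int G_0\,dm=0$, which proves the claim.

We may now regard $m$ as a measure on $SM\times\RR$. Given $\psi\in C_c^\infty(SM\times\RR)$, extend it from the kink jets to a smooth function $\tilde\psi(x,u,p)$ with compact support in $\{|u|<1,\ p\neq0\}$. Evaluate the vector field $\tilde\psi\,p/|p|$ along $j_i$. Its divergence, multiplied by $\eps_i$, is $G(j_i)+O(\eps_i(1-|u_i|))$, where $G$ is admissible and equals $\partial_t\psi$ on kink jets. The divergence theorem gives $\int\partial_t\psi\,dm=0$. Therefore $m=m_0\times dt$.
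\end{proof}

Taking $G=\frac12|p|^2+W(u)$ gives $\sigma m_0(SM)=1$. Suppose $M$ is oriented, and let $J$ be the rotation by $\pi/2$. Taking for $G$ the product of $|p|^2$ and a function of $(x,p/|p|)$, we see that $\mu_{u_i}/\mu_{u_i}(SM)$ converges to the measure $\mu$ given by
\begin{equation}\label{eq:mu}
\int\varphi\,d\mu=\frac\sigma2\int\big(\varphi(x,J\nu)+\varphi(x,-J\nu)\big)\,dm_0(x,\nu).
\end{equation}

\section{Proof of Theorem \ref{theo:main} (a)}

Passing to a double cover, we may assume that $M$ is oriented. We drop the index $i$ when no limit is being taken. Here $W(t)=\pi^{-2}(1+\cos\pi t)$, so $w:=\pi(1+u)$ solves $\eps^2\Delta w=\sin w$.

At $(x,v)\in SM$, let $X$ and $Y$ be the horizontal lifts of $v$ and $Jv$, and let $\Theta$ generate the rotation of the fibers. Then $X$ generates the geodesic flow, all three fields preserve the Liouville measure, and
\[ [\Theta,X]=Y,\qquad[\Theta,Y]=-X,\qquad[X,Y]=K\Theta, \]
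where $K$ is the Gauss curvature. Say that $\varphi:SM\to\CC$ has \emph{weight} $k$ if $\Theta\varphi=\mathrm ik\varphi$. The derivations
\[ D:=\eps(X-\mathrm iY),\qquad\bar D:=\eps(X+\mathrm iY) \]
respectively raise and lower the weight by one. Viewing $w$ as a function on $SM$,
\[ \bar DDw=\sin w,\qquad[\bar D,D]=-2\mathrm i\eps^2K\Theta,\qquad D^lw=\eps^l\nabla^lw(v-\mathrm iJv,\dots,v-\mathrm iJv). \]

We first derive approximate conservation laws. Define a formal power series $f=\sum_{k\geq1}\lambda^kf_k$ by
\begin{equation}\label{eq:backlund}
\sin f=\lambda D(w-f).
\end{equation}
This determines $f_k$ recursively. It has weight $k$, and it is a universal polynomial in $Dw,\dots,D^kw$ without constant term. Put $R:=\bar Df-\lambda\sin(w-f)$. By \eqref{eq:backlund},
\[ D\bar Df=DR+\cos(w-f)\sin f. \]
Apply $\bar D$ to \eqref{eq:backlund} and use $\sin w=\sin(w-f)\cos f+\cos(w-f)\sin f$. The result is
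\[ R\cos f+\lambda DR=2\mathrm i\lambda\eps^2K\,\Theta f . \]
Solving recursively and using \eqref{eq:jets}, we find that every coefficient of $R$ is $O(\eps^2(1-|u|))$, and that $R=0$ if $K\equiv0$. Now set
\[ \sum_{k\geq0}\lambda^kP_k:=\lambda^{-2}(1-\cos f),\qquad\sum_{k\geq0}\lambda^kQ_k:=1-\cos(w-f). \]
The functions $P_k$ and $Q_k$ have weights $k+2$ and $k$. As functions of the jet, they vanish to second order at the constants $w=0,2\pi$. By \eqref{eq:backlund},
\[ \bar D(1-\cos f)=R\sin f+\lambda^2D\big(1-\cos(w-f)\big), \]
and so
\begin{equation}\label{eq:law}
\bar DP_k-DQ_k=O\big(\eps^2(1-|u|)^2\big),
\end{equation}
with no error if $K\equiv0$.

Let $\varphi\in C^\infty(SM)$ have weight $-(k+1)$, and put
\[ G:=P_k\,(X+\mathrm iY)\varphi-Q_k\,(X-\mathrm iY)\varphi . \]
This has weight zero, so it does not depend on $v$. It is therefore an admissible function of the jet, for $n=k+2$. Multiply \eqref{eq:law} by $\varphi$ and integrate by parts on $SM$. By \eqref{eq:L1},
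\begin{equation}\label{eq:G.zero}
\frac1{\eps_iE_i}\int_MG(j_i)=O(\eps_i).
\end{equation}

Next we evaluate $G$ at the kink jet $j(x,\nu,t)$, choosing $v=-J\nu$. We may compute on the flat kink, where $w'=2\sech t$, $D=-\mathrm i\partial_t$ and $\bar D=\mathrm i\partial_t$. With $\xi:=-\mathrm i\lambda$, equation \eqref{eq:backlund} reads $\sin f=\xi(w'-f')$. Its solution is
\[ \tan\frac f2=\frac{\xi\sech t}{1-\xi\tanh t}. \]
Indeed, with $I:=1-2\xi\tanh t+\xi^2$ this formula gives
\[ \sin f=\frac{2\xi\sech t\,(1-\xi\tanh t)}{I},\quad f'=\frac{2\xi\sech t\,(\xi-\tanh t)}{I},\quad1-\cos f=\frac{2\xi^2\sech^2t}{I}. \]
By \eqref{eq:law} and decay as $|t|\to\infty$, we have $Q_k=-P_k$ on the kink. Hence $G=-2Q_k(t)\,X\varphi(x,-J\nu)$, and
\[ \sum_{k\geq0}\lambda^k\int_\RR Q_k\,dt=\int_\RR\frac{2\sech^2t}{I}\,dt=\frac2\xi\log\frac{1+\xi}{1-\xi}=4\sum_{l\geq0}\frac{\xi^{2l}}{2l+1}. \]
In particular $\int Q_k\,dt\neq0$ for every even $k$. For such $k$, \eqref{eq:kinks} and \eqref{eq:G.zero} give
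\[ \int X\varphi(x,-J\nu)\,dm_0=0 . \]

If $\varphi$ has odd weight, then $X\varphi$ is even in $v$. So by \eqref{eq:mu}, $\int X\varphi\,d\mu=0$ for all $\varphi$ of negative odd weight, and by conjugation for all $\varphi$ of odd weight. If $\varphi$ has even weight, then $X\varphi$ is odd in $v$ and the integral vanishes by symmetry. Expanding in Fourier series along the fibers, $\int X\varphi\,d\mu=0$ for every smooth $\varphi$. Thus $\mu$ is invariant.

Finally, suppose the energies are bounded. A nonzero limit interface is a finite geodesic network with integer multiplicities, by Lemma \ref{lemm:HT}. Its lift to $SM$ is a multiple of $\mu$. An invariant measure supported on finitely many compact orbit segments is supported on periodic orbits, and has constant density on each. This yields (a). \qed

\section{Some results on planar solutions}

We turn to (b), and first study solutions $U:\RR^2\to[-1,1]$ of
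\begin{equation}\label{eq:AC}
\Delta U=W'(U).
\end{equation}
Write $z$ for a point of $\RR^2$, $t^+:=\max\{t,0\}$, $\cL_U:=\Delta-W''(U)$ and $V:=W''(H)$. The operator $\cS:=-\partial_y^2+V(y)$ has essential spectrum $[1,\infty)$ and finitely many eigenvalues $\beta_j^2$, where
\[ 0=\beta_0<\beta_1<\dots<\beta_N<1 . \]
The eigenfunction $\psi_j$ changes sign $j$ times, and $\psi_0=H'$. Put $\beta_*:=\beta_1$ if $N\geq1$, and $\beta_*:=1$ if $N=0$.

We say that $U$ has $2k$ \emph{ends} if there are half-lines $\ell_1,\dots,\ell_{2k}$ with distinct directions, Cartesian coordinates $(s_j,y_j)$ with $\ell_j=\{s_j\geq0,\ y_j=0\}$, and $c>0$ such that
\[ U-H(y_j)=O(e^{-c|z|})\text{ on }\{|y_j|\leq cs_j\},\qquad1-|U|=O(e^{-c|z|})\text{ elsewhere}. \]
Lemma \ref{lemm:four} collects the known facts about four-ended solutions, and defines their \emph{opening}. We often use the following consequence of interpolation. If all derivatives of a function are bounded, then exponential decay in $L^2$ implies pointwise exponential decay of each derivative, with an arbitrarily small loss in the rate.

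To move the ends, choose cutoffs $\chi_j$ with $|\nabla^n\chi_j|\leq C_n|z|^{-n}$, supported in disjoint narrow sets $\{|y_j|\leq c's_j,\ s_j\geq R\}$ and equal to $1$ on smaller sets of the same form. For small $p=(a_j,b_j)_j$, let $\Phi_p$ be the diffeomorphism given on $\supp\chi_j$ by
\[ s_j+\mathrm iy_j\mapsto e^{\mathrm ib_j\chi_j}(s_j+\mathrm iy_j)+\mathrm ia_j\chi_j, \]
and by the identity elsewhere. It changes $|z|$ by a bounded amount. The pullback $g_p$ of the Euclidean metric is smooth in $p$, uniformly in $z$, and is Euclidean where the $\chi_j$ are locally constant. Put
\[ Z_p:=\tfrac d{dt}\big|_{t=0}U\circ\Phi_{tp}=\sum_j\chi_j\,(a_j+b_js_j)H'(y_j)+O(|p|e^{-c|z|}), \]
so that $\cL_UZ_p=O(|p|e^{-c|z|})$ for some $c>0$. For a function $u$, set
\begin{equation}\label{eq:F}
F_u(p,\phi):=\Delta_{g_p}(u+\phi)-W'(u+\phi).
\end{equation}
This vanishes exactly when $(u+\phi)\circ\Phi_p^{-1}$ solves \eqref{eq:AC}. If $u=U$ near the supports of the $\chi_j$, then $DF_u(0,0)(p,\phi)=\cL_u(\phi-Z_p)$. Let $\cX^n_\gamma$ be the space with norm $\sum_{l\leq n}\|e^{\gamma|z|}\nabla^l\phi\|_{L^2}$.

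The first two lemmas are variants of the linear theory in \cite{dPKP}. We include proofs because the range of exponents matters.

\begin{lemm}\label{lemm:ode}
Let $(\Delta-V(y))w=f$ on $\{(s,y):s\geq0\}$. Suppose $\|w(s,\cdot)\|_{L^2}=O(e^{c_0s})$ with $c_0<\beta_*$, and $\|f(s,\cdot)\|_{L^2}=O(e^{-c_1s})$. If $0<c<\min\{c_1,1\}$ and $c\notin\{\beta_j\}$, then there are constants $a_0,b_0,A_j$ with
\[ w=(a_0+b_0s)H'+\sum_{0<\beta_j<c}A_je^{-\beta_js}\psi_j+O_{L^2(dy)}(e^{-cs}). \]
\end{lemm}

\begin{proof}
The equation is $\partial_s^2w=\cS w+f$. Its projections onto the $\psi_j$ with $\beta_j<c$ are scalar ODEs, which give the displayed terms. On the orthogonal complement, $\sqrt\cS\geq c'$ for some $c'>\max\{c,c_0\}$. There
\[ -\tfrac12\int_0^\infty\cS^{-1/2}e^{-|s-s'|\sqrt\cS}f(s')\,ds'=O(e^{-cs}) \]
is a solution. By the growth bound, $w$ differs from it by $e^{-s\sqrt\cS}w_0$ for some $w_0$.
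\end{proof}

\begin{lemm}\label{lemm:linear}
Let $U$ have $2k$ ends.
\begin{enumerate}
\item[(a)] Let $q$ be bounded, with $q-W''(U)\to0$ at infinity, and let $0<\gamma_0\leq\gamma<\beta_*$. If $\phi\in\cX^2_{\gamma_0}$ and $(\Delta-q)\phi\in\cX^0_\gamma$, then
\[ \|\phi\|_{\cX^2_\gamma}\leq C\big(\|(\Delta-q)\phi\|_{\cX^0_\gamma}+\|\phi\|_{L^2(B_R)}\big), \]
with $C$ and $R$ independent of $\phi$.
\item[(b)] For small $\gamma>0$, the range of $\cL_U:\cX^2_\gamma\to\cX^0_\gamma$ is closed. Its annihilator $\cK:=\{\phi\in\cX^0_{-\gamma}:\cL_U\phi=0\}$ is finite-dimensional, and each element of $\cK$ lies in $Z_p+\cX^2_\gamma$ for some $p$.
\item[(c)] If also $\cL_U$ is injective on $\cX^2_\gamma$, then $(p,\phi)\mapsto\cL_U(\phi-Z_p)$ maps $\RR^{4k}\times\cX^2_\gamma$ onto $\cX^0_\gamma$.
\end{enumerate}
\end{lemm}

\begin{proof}
We first prove (a). Let $\varrho(r):=\gamma\min\{r,T\}+\gamma_0(r-T)^+$. All constants will be independent of $T$. For $\phi\in C^\infty_c(\{s>0\})$,
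\begin{equation}\label{eq:model}
\|e^{\varrho(s)}\phi\|_{L^2}\leq C\|e^{\varrho(s)}(\Delta-V(y))\phi\|_{L^2}.
\end{equation}
For the component $h(s)H'(y)$, this follows from $h(s)=\int_s^\infty(s'-s)h''(s')\,ds'$, the bound $\varrho'\geq\gamma_0$, and Young's inequality. For $\phi$ orthogonal to $H'$ on each line $s=\text{const}$, it follows from
\[ -\int e^{2\varrho}\phi\,(\Delta-V)\phi=\int|\nabla(e^\varrho\phi)|^2+(V-\varrho'^2)e^{2\varrho}\phi^2\geq(\beta_*^2-\gamma^2)\int e^{2\varrho}\phi^2 . \]
The same computation proves \eqref{eq:model} on $\RR^2$ for $\Delta-1$ and the weight $e^{\varrho(|z|)}$.

Now let $\phi$ be supported outside $B_R$. Split it, by cutoffs with derivatives $O(1/R_1)$, into pieces supported in the half-strips $\{s_j>0,\ |y_j|\leq2R_1\}$ and a piece supported at distance at least $R_1$ from the ends. Take first $R_1$ and then $R$ large. On the $j$th half-strip, $|z|-s_j$ is bounded independently of $R_1$, and $q-V(y_j)$ is small. On the last piece $q-1$ is small. Apply the model estimates to the pieces. The errors and commutators can be absorbed, since the weighted norm of $\nabla\phi$ is controlled by those of $\phi$ and $(\Delta-q)\phi$. We get
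\[ \|e^{\varrho(|z|)}\phi\|_{L^2}\leq C\|e^{\varrho(|z|)}(\Delta-q)\phi\|_{L^2}. \]
By density this applies to any $\phi\in\cX^2_{\gamma_0}$ after cutting it off near $B_R$. Letting $T\to\infty$ and using interior estimates yields (a), with a larger $R$.

By (a) and Rellich's theorem, $\cL_U$ has closed range and finite-dimensional kernel. Let $\phi\in\cK$, so that $\phi=O(e^{\gamma|z|})$. Away from a bounded neighborhood of the ends, $W''(U)\geq\frac12$. The maximum principle on balls therefore gives
\[ |\phi|+|\nabla\phi|\leq Ce^{2\gamma|z|-c\dist(z,\cup_j\ell_j)}. \]
For small $\gamma$, it follows that $(1-\sum\chi_j)\phi$ and $(\Delta-V(y_j))(\chi_j\phi)$ are $O(e^{-4\gamma|z|})$. Lemma \ref{lemm:ode}, applied to $\chi_j\phi$ with $c=2\gamma$, shows that $\phi\in Z_p+\cX^2_\gamma$ for some $p$. This yields (b).

For such a $\phi$, Green's formula gives $\int\phi\,\cL_UZ_{p'}=\sigma\sum_j(a_jb_j'-b_ja_j')$. If this vanishes for all $p'$, then $p=0$ and $\phi\in\cX^2_\gamma$. This yields (c).
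\end{proof}

\begin{lemm}\label{lemm:sard}
For almost every $\alpha\in(0,\pi)$ the following holds. Let $U$ be a four-ended solution of opening $\alpha$, let $\ell_1,\ell_2$ be adjacent ends, and let $\gamma$ be small. Then the map in Lemma \ref{lemm:linear}(c) remains onto when restricted to $a_1=b_1=a_2=b_2=0$.
\end{lemm}

\begin{proof}
The unrestricted map is onto by Lemma \ref{lemm:four}. So it suffices to show that elements of $\cK$ realize every value of $(a_1,b_1,a_2,b_2)$. Translations realize every $(a_1,0,a_2,0)$, and rotations turn the two ends equally. It remains to find an element of $\cK$ that changes the opening.

We work with functions that are even in both coordinates. A symmetric configuration of four ends is described by two numbers, its opening and its offset. For each configuration fix an even function $u$ that equals $H(y_j)$ on a cone around each end and is exponentially close to $\pm1$ elsewhere. Consider $F_u$ for small symmetric $p\in\RR^2$ and even $\phi\in\cX^2_\gamma$, with $\gamma$ small and rational. Here $p$ is a local coordinate on the space of configurations. Hence countably many of these smooth maps suffice to represent every even four-ended solution as a zero, with $\gamma$ as small as we like.

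At such a zero $DF_u$ is onto and has finite-dimensional kernel, by Lemma \ref{lemm:linear} and averaging over the reflections. The zeros with these properties form countably many second countable finite-dimensional manifolds. By Sard's theorem, almost every $\alpha$ is a regular value of the opening on all of them. A tangent vector along which the opening varies gives the required element of $\cK$.
\end{proof}

\begin{lemm}\label{lemm:product}
Let $U$ be four-ended with opening $\alpha$, and let $\ell_1,\ell_2$ bound a sector in which $U\to1$. For $0<c<\min\{\beta_*,\sin\alpha\}$ and $n\leq2$,
\[ \big|\nabla^n\big(U-H(y_1)H(y_2)\big)\big|\leq C\big(e^{-c|z|}+e^{-y_1^+-y_2^+}\big)\quad\text{on }\RR^2 . \]
\end{lemm}

\begin{proof}
Number the ends cyclically. Let $\tilde U$ equal $\pm H(y_j)H(y_{j+1})$ in the sector between $\ell_j$ and $\ell_{j+1}$, with the sign of $U$ there. Patch these functions smoothly across the half-strips $|y_j|\leq1$ and over a compact set. In each sector $|y_j|+|y_{j+1}|\geq|z|\sin\alpha-C$. The function $W'(t_1)t_2+t_1W'(t_2)-W'(t_1t_2)$ vanishes when $t_1=\pm1$ and when $t_2=\pm1$. Hence
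\[ \Delta\tilde U-W'(\tilde U)=O(e^{-|z|\sin\alpha}). \]
The difference $U-\tilde U$ decays at some exponential rate. By Lemma \ref{lemm:linear}(a), with $q$ the difference quotient of $W'$, it decays at every rate below $\min\{\beta_*,\sin\alpha\}$. Finally, $y_1+y_3$ and $y_2+y_4$ are constant by symmetry. So $\tilde U-H(y_1)H(y_2)$ and its derivatives are $O(e^{-y_1^+-y_2^+})$.
\end{proof}

We now find the exact decay along an end when the opening $\theta<\pi/2$ is nearly a right angle. Write $\kappa:=\cos\theta$ and $\omega:=\sin\theta$, and assume that
\begin{equation}\label{eq:kappa}
0<\kappa<10^{-3}\min\big\{\beta_*,(1-\beta_N^2)^{1/2}\big\}.
\end{equation}
Then $\omega>\beta_N$. Put $\beta:=\min\{\beta_*,\omega\}$, so $\beta=\beta_1$ if $N\geq1$ and $\beta=\omega$ if $N=0$. Let $f_\kappa$, $A(\kappa)$, $B(\kappa)$ be as in Lemma \ref{lemm:scattering}, and note that $A(\kappa)\neq0$.

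\begin{prop}\label{prop:tail}
Let $U$ be a four-ended solution of opening $\theta$, placed in the $(s,y)$-plane so that, in Lemma \ref{lemm:product}, $y_1=y$ and $y_2=d:=\omega s-\kappa y$. Put $v:=U-H(y)$. There are $\eta>0$ and a nonzero solution $\psi$ of $\cS\psi=\beta^2\psi$ such that
\begin{equation}\label{eq:tail}
\big|\nabla^n\big(v-e^{-\beta s}\psi(y)\big)\big|\leq Ce^{-(\beta+\eta)s+2\kappa y^+}\quad\text{for }s\geq0,\ n\leq2 .
\end{equation}
The function $\psi$ is a multiple of $\psi_1$ if $N\geq1$, and of $f_\kappa$ if $N=0$.
\end{prop}

\begin{proof}
Let $G:=H(d)-1$ and $m(y):=e^{-\kappa y}f_\kappa(y)/A(\kappa)$. Then
\[ m''-Vm=-2\kappa m'-m,\qquad|m-1|+|m'|\leq Ce^{-2\kappa y^+}. \]
Put $w:=v-Gm$ and $c:=\frac9{10}\beta$. By Lemma \ref{lemm:product},
\begin{equation}\label{eq:w}
|w|\leq C\big(e^{-c|z|}+e^{-2\kappa y^+-d^+}\big).
\end{equation}
With $Q(h,t):=W'(h+t)-W'(h)-W''(h)t$, a direct computation gives
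\[ f:=(\Delta-V)w=Q(H(y),Gm+w)-mQ(1,G)+2\kappa\big(H'(d)+G\big)m' . \]
The function $Q(h,t)/t^2$ is smooth, and $H'(d)+G=O(G^2)$. Hence
\[ |f|\leq C\big(w^2+|G||w|+G^2e^{-2\kappa y^+}\big). \]
For $s\geq0$ we have $|G|\leq Ce^{-d^+}$ and $d^++\kappa y^+\geq\max\{\omega s,\kappa|y|\}$. So by \eqref{eq:kappa} and \eqref{eq:w},
\[ |f|\leq Cw^2+Ce^{-s-\kappa|y|/2}. \]

By \eqref{eq:w}, $\|w(s,\cdot)\|_{L^2}$ decays exponentially. If it decays at rate $c'$, then $\|f(s,\cdot)\|_{L^2}$ decays at every rate below $\min\{2c',1\}$. We apply Lemma \ref{lemm:ode} repeatedly, with $a_0=b_0=0$ because $w$ decays. After finitely many steps, one of two things happens, for some $\eta>0$:
\begin{enumerate}
\item[(i)] $w=A_je^{-\beta_js}\psi_j+O(e^{-(\beta_j+\eta)s})$, with $j\geq1$ and $A_j\neq0$;
\item[(ii)] $w=O(e^{-(\omega+\eta)s})$.
\end{enumerate}
Recall that $G=-ae^{-d}+O(e^{-2d})$ and $\omega>\beta_N$. So \eqref{eq:tail} holds with $(\beta,\psi)$ replaced by $(\beta_j,A_j\psi_j)$ in case (i), and by $(\omega,-af_\kappa/A(\kappa))$ in case (ii). These profiles change sign $j$ times and $N+1$ times, respectively. It thus suffices to show that the profile cannot change sign twice.

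Let $o$ be the center of symmetry of $U$. Let $\Omega$ be the open quadrant, bounded by the symmetry axes, that contains the far part of $\ell_1$. By Lemma \ref{lemm:four}, $\partial_yU>0$ on $\bar\Omega\setminus\{o\}$, while $\partial_sU$ is positive on one boundary ray and negative on the other. The quotient $h:=\partial_sU/\partial_yU$ solves $\Div((\partial_yU)^2\nabla h)=0$.

Suppose that the closure of a component $\Omega'$ of $\{h\neq0\}\cap\Omega$ misses $\partial\Omega\setminus\{o\}$. Testing with $h\zeta^2\mathbf 1_{\Omega'}$ gives
\[ \int_{\Omega'}(\partial_yU)^2|\nabla h|^2\zeta^2\leq4\int(\partial_sU)^2|\nabla\zeta|^2\quad\text{for }\zeta\in C_c^\infty(\RR^2\setminus\{o\}). \]
We have $\nabla U(o)=0$ and $\int_{B_R}|\nabla U|^2\leq CR$. So we can let $\zeta\to1$ with the right side tending to zero. Then $h$ is constant on $\Omega'$, which is impossible. Thus every component reaches the boundary ray of its sign. It follows that $\{h>0\}$ and $\{h<0\}$ are both connected in $\Omega$.

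If the profile changed sign twice, $\partial_sU$ would have alternating signs on three horizontal half-lines in $\Omega$. Join the outer two by an arc in their common component. The resulting curve separates the middle half-line from $\partial\Omega$, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{theo:main} (b)}

We first construct the model for the vertex, and then place it on a sphere.

\begin{prop}\label{prop:six}
If $W$ is not sine-Gordon, then \eqref{eq:AC} has a six-ended solution with an end whose direction is not opposite to that of any other end. For some $\theta\in(0,\pi/2)$, the directions can be taken arbitrarily close to $0,\ \theta,\ \pi-\theta,\ \pi,\ \pi+\theta,\ 2\pi-\theta$.
\end{prop}

\begin{proof}
Suppose $N=0$ and $B\equiv0$. By Lemma \ref{lemm:scattering} and evenness, $V=1-2\sech^2y$. Its ground state is $H'$, so $H'=\frac2\pi\sech y$, and $W(H)=\frac12H'^2=\pi^{-2}(1+\cos\pi H)$. This is excluded. By analyticity, if $N=0$ then $B(\kappa)\neq0$ for all small $\kappa>0$.

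We can therefore fix $\theta$ so that \eqref{eq:kappa} holds, Lemma \ref{lemm:sard} applies to both $\theta$ and $\pi-2\theta$, and
\begin{equation}\label{eq:cases}
\text{either}\quad N\geq1,\qquad\text{or}\quad N=0\text{ and }B(\kappa)\neq0 .
\end{equation}
Let $U,v,\psi$ be as in Proposition \ref{prop:tail}, and put $c:=\frac9{10}\beta$. We will next choose $\gamma$ small, and finally $L$ large. Constants do not depend on $L$.

\emph{Step 1: the approximate solution.} In the $(x,y)$-plane put $d_\pm:=\omega(\frac L2\mp x)-\kappa y$. The lines $y=0$, $d_-=0$ and $d_+=0$ bound an acute isosceles triangle with vertices
\[ P_\pm:=(\pm\tfrac L2,0),\qquad P_0:=(0,\tfrac{\omega L}{2\kappa}). \]
Let $U_\pm(x,y):=U(\frac L2\mp x,y)$. Let $U_0$ be a translate of a fixed four-ended solution of opening $\pi-2\theta$, placed so that $y_1=d_-$ and $y_2=d_+$ in Lemma \ref{lemm:product}. Each $U_i$ has two ends along sides of the triangle. We call its other two ends \emph{outer}.

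Fix a smooth $\zeta:\RR\to[0,1]$ that equals $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$. Write $\langle x\rangle:=(1+x^2)^{1/2}$ and $\tilde v(s,y):=\zeta(s-L)v(s,y)$. Define
\begin{align*}
\hat u&:=H(y)+\tilde v(\tfrac L2+x,y)+\tilde v(\tfrac L2-x,y),\\
\bar u&:=U_0+\zeta(y-\langle x\rangle-2L)\,(\hat u-U_0),
\end{align*}
and let $\hat\cE:=\Delta\hat u-W'(\hat u)$ and $\cE:=\Delta\bar u-W'(\bar u)$.

The function $\hat u$ is even in $x$, and equals $U_-$ for $x\leq-\frac L2$. For $x\leq0$ write $s:=x+\frac L2$ and $v_+:=v(L-s,y)$. Then
\begin{equation}\label{eq:E1}
\hat\cE=\Delta\big(\zeta(-s)v_+\big)-W'\big(U+\zeta(-s)v_+\big)+W'(U).
\end{equation}
For $1\leq s\leq\frac L2$, with $H=H(y)$, this is
\begin{equation}\label{eq:E2}
\begin{split}
\hat\cE&=W'(H+v)+W'(H+v_+)-W'(H)-W'(H+v+v_+)\\
&=-W'''(H)\,vv_++O\big(|vv_+|(|v|+|v_+|)\big).
\end{split}
\end{equation}
Thus $\hat\cE$ is supported in $\{|x|\leq\frac L2\}$, and \eqref{eq:tail} gives
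\begin{equation}\label{eq:E3}
|\hat\cE|\leq Ce^{-\beta L+4\kappa y^+}.
\end{equation}
For $y\leq0$, Lemma \ref{lemm:product} also gives $|\hat\cE|\leq Ce^{-\kappa|y|}$.

On $\{0\leq y\leq2L+\langle x\rangle\}$ we compare both $\hat u$ and $U_0$ with $H(d_-)H(d_+)$, using Lemma \ref{lemm:product}. For $U_0$ we use the rate $1.99\kappa<\sin2\theta$. On this set
\[ d_-^++d_+^+\geq(\omega-5\kappa)L+\tfrac12(|x|-\tfrac L2)^+-C. \]
Where $\tilde v(\frac L2\mp x,y)$ differs from $v(\frac L2\mp x,y)$, the same lower bound holds for $d_\pm$ alone. Hence, on this set and for $n\leq2$,
\begin{equation}\label{eq:match}
|\nabla^n(\hat u-U_0)|\leq C\Big(e^{-cy}+e^{-1.99\kappa|z-P_0|}+e^{-(\omega-5\kappa)L-\frac12(|x|-L/2)^+}\Big).
\end{equation}
Moreover $|z-P_0|\geq(\frac{\omega L}{2\kappa}-2L-1)/\sqrt2$ there, so the middle term is at most $Ce^{-0.7L}$.

By \eqref{eq:E3} and \eqref{eq:match}, $|\cE|\leq Ce^{-0.7\beta L}$ everywhere. Also $|\cE|\leq Ce^{-c'|z|}$ for $|z|\geq C'L$, for some $c',C'>0$. Let $\cX^n$ be defined like $\cX^n_\gamma$, but with the weight $e^{\gamma\min_i|z-P_i|}$. For $\gamma$ small and $L$ large we obtain
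\begin{equation}\label{eq:E4}
\|\cE\|_{\cX^0}\leq e^{-2\beta L/3}.
\end{equation}

\emph{Step 2: the exact solution.} Choose cutoffs $\chi_j$ for the six outer ends, fixed relative to their vertices. Those of $U_\pm$ can be supported in $\{\pm x>\frac L2,\ y<|x|\}$, and those of $U_0$ in $\{y>2L+\langle x\rangle\}$. On each support, $\bar u$ equals the corresponding $U_i$. We use these cutoffs to define $\Phi_p$, $Z_p$ and $F:=F_{\bar u}$ for $p\in\RR^{12}$. The map $F:\RR^{12}\times\cX^2\to\cX^0$ has second derivatives bounded near the origin, uniformly in $L$. We claim that
\[ DF(0,0):(p,\phi)\mapsto\cL_{\bar u}(\phi-Z_p) \]
has a right inverse that is bounded uniformly in $L$.

Let $\Omega_i$ be the Voronoi cell of $P_i$. The triangle is acute. So for a fixed $\delta>0$, the cell $\Omega_i$ lies at distance at least $2\delta L$ from the line opposite $P_i$, on the same side as $P_i$. Choose cutoffs $\zeta_i$ that equal $1$ on $\Omega_i$, are supported within $\delta L$ of it, and have first and second derivatives $O(1/L)$. Then
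\begin{equation}\label{eq:close}
\sup_{\supp\zeta_i}|\bar u-U_i|\to0\quad\text{as }L\to\infty .
\end{equation}
For $i=0$ this follows from \eqref{eq:match}. For $i=\pm$ it follows from Lemma \ref{lemm:product}. Indeed, that lemma gives $|v|\leq Ce^{-cd^+}$, so $\hat u-U_\pm\to0$ where $d_\mp\geq\delta L$. If also $y\geq2L$, then both $U_0$ and $U_\pm$ equal $H(d_\pm)+o(1)$.

Given $f\in\cX^0$, use Lemma \ref{lemm:sard} to solve $\cL_{U_i}(\phi_i-Z_{p_i})=f\mathbf 1_{\Omega_i}$, with $p_i$ moving only the outer ends of $U_i$. We do so by a fixed bounded right inverse, with weights centered at $P_i$. Put $\phi:=\sum\zeta_i\phi_i$ and $p:=(p_i)_i$. The weight of $\cX^n$ is at most $e^{\gamma|z-P_i|}$, with equality on $\Omega_i$. So $|p|+\|\phi\|_{\cX^2}\leq C\|f\|_{\cX^0}$. Furthermore,
\[ \cL_{\bar u}(\phi-Z_p)-f=\sum_i\Big([\Delta,\zeta_i]\phi_i+\big(W''(U_i)-W''(\bar u)\big)\zeta_i\phi_i+(\zeta_i-1)\cL_{U_i}Z_{p_i}\Big) \]
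has norm $o(1)\|f\|_{\cX^0}$. A Neumann series proves the claim.

By \eqref{eq:E4} and the contraction mapping principle, $F$ has a zero with
\begin{equation}\label{eq:small}
|p|+\|\phi\|_{\cX^2}\leq Ce^{-2\beta L/3}.
\end{equation}
Then $u:=(\bar u+\phi)\circ\Phi_p^{-1}$ solves \eqref{eq:AC} and has six ends. By \eqref{eq:close}, $|u|\leq1+o(1)$. Since $W'>0$ just to the right of $1$, the maximum principle gives $|u|\leq1$.

Let $t_-$ and $t_+$ be the angles by which $\Phi_p$ tilts the two horizontal ends upward. It suffices to show that $t_-+t_+\neq0$.

\emph{Step 3: a formula for the tilt.} Let $Y:=\partial_yU+\frac\kappa\omega\partial_sU$. This is a derivative of $U$ along the lines $d=\text{const}$, so $\cL_UY=0$. Lemma \ref{lemm:product} for $y\geq0$, and the central symmetry of $U$ for $y\leq0$, give
\begin{equation}\label{eq:Y1}
|Y|+|\nabla Y|\leq Ce^{-c|y|}.
\end{equation}
Taking the geometric mean of this with the bound from \eqref{eq:tail},
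\begin{equation}\label{eq:Y2}
|Y-H'(y)|\leq Ce^{-\beta s/2-(c/2-\kappa)|y|}\quad\text{for }s\geq0 .
\end{equation}
Patch $Y(\frac L2+x,y)$ for $x\leq0$ to $Y(\frac L2-x,y)$ for $x\geq0$ by a partition of unity on $|x|\leq1$, keeping the result even in $x$. Multiply by $\zeta(y-\langle x\rangle-L)$, and call the product $\bar Y$. By \eqref{eq:tail} and \eqref{eq:Y1},
\begin{equation}\label{eq:LY}
|\cL_{\bar u}\bar Y|\leq Ce^{-\beta L/2+3\kappa L}+Ce^{-cL}\leq Ce^{-2\beta L/5}.
\end{equation}
On the support of $Z_p$ we have $\cL_{\bar u}\bar Y=0$. Along the horizontal ends $\bar Y$ is asymptotic to $\partial_y\bar u$, and along the other four it decays exponentially or vanishes. Green's formula therefore gives $\int\bar Y\cL_{\bar u}Z_p=\sigma(t_-+t_+)$.

Now multiply
\[ 0=F(p,\phi)=\cE+\cL_{\bar u}(\phi-Z_p)+O_{\cX^0}(e^{-4\beta L/3}) \]
by $\bar Y$ and integrate. The embedding $\cX^0\subset L^1$ is uniform in $L$. Since $\frac23+\frac25>1$, \eqref{eq:small} and \eqref{eq:LY} give $\int\phi\,\cL_{\bar u}\bar Y=o(e^{-\beta L})$. On the support of $\bar Y$ we have $\cE=\hat\cE$. By \eqref{eq:E3}, \eqref{eq:Y1} and \eqref{eq:Y2}, removing the cutoffs in $\bar Y$ changes $\int\bar Y\hat\cE$ by $o(e^{-\beta L})$. We conclude that
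\begin{equation}\label{eq:tilt}
\sigma e^{\beta L}(t_-+t_+)=2\int_0^{L/2}I_L(s)\,ds+o(1),\qquad I_L(s):=e^{\beta L}\int_\RR\hat\cE\,Y\,dy .
\end{equation}

\emph{Step 4: the tilt is not zero.} The functions $I_L$ are uniformly bounded. By \eqref{eq:tail}, \eqref{eq:E2}, \eqref{eq:Y1} and \eqref{eq:Y2}, there is $\eta'>0$ such that
\begin{equation}\label{eq:I}
I_L(s)=-\Pi+O(e^{-\eta's})\quad\text{for }1\leq s\leq\tfrac L2,\qquad\Pi:=\int_\RR W'''(H)H'\psi^2\,dy .
\end{equation}
Since $W'''(H)H'=V'$ and $\psi''=(V-\beta^2)\psi$,
\[ \Pi=\Big[(V-\beta^2)\psi^2-\psi'^2\Big]_{-\infty}^{\infty}. \]

Suppose $N=0$. Then $\psi=C_0f_\kappa$ with $C_0\neq0$, and $1-\beta^2=\kappa^2$. Lemma \ref{lemm:scattering} gives $\Pi=4C_0^2\kappa^2A(\kappa)B(\kappa)$, which is nonzero by \eqref{eq:cases}. Hence, for large $L$,
\[ \sigma e^{\beta L}(t_-+t_+)=-\Pi L+O(1)\neq0 . \]

Suppose instead that $N\geq1$. Then $\psi$ is an eigenfunction and is $O(e^{-3\kappa|y|})$, so $\Pi=0$. Fix $S\geq1$. By \eqref{eq:tail} and \eqref{eq:E1}, $e^{\beta L}\hat\cE\to\cL_U(\zeta(-s)e^{\beta s}\psi)$ on $\{0\leq s\leq S\}$ as $L\to\infty$. By dominated convergence and Green's formula,
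\[ \lim_{L\to\infty}\int_0^SI_L\,ds=e^{\beta S}\int_\RR\psi\,(\beta Y-\partial_sY)(S,y)\,dy . \]
By \eqref{eq:tail},
\[ \beta Y-\partial_sY=\beta H'+2\beta e^{-\beta s}\big(\psi'-\tfrac{\beta\kappa}\omega\psi\big)+O\big(e^{-(\beta+\eta)s+2\kappa y^+}\big). \]
Since $\int\psi H'=\int\psi\psi'=0$, the limit above is $-2\beta^2\frac\kappa\omega\int\psi^2+O(e^{-\eta S})$. Using \eqref{eq:I} on $[S,\frac L2]$ and letting $S\to\infty$, we get
\[ \lim_{L\to\infty}\sigma e^{\beta L}(t_-+t_+)=-\frac{4\beta^2\kappa}\omega\int_\RR\psi^2\neq0 . \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main} (b)]
Let $U$ now denote the solution from Proposition \ref{prop:six}. Its ends have directions $\tau_1,\dots,\tau_6$ in counterclockwise order, and lie on lines $\{z\cdot J\tau_j=r_j\}$.

\emph{Step 1: the surface.} The tensor $(\frac12|\nabla U|^2+W(U))\operatorname{Id}-dU\otimes dU$ is symmetric and divergence free. Pairing it with the rotation field $Jz$ on large discs gives $\sum r_j=0$. The vectors $\tau_1+\tau_2$ and $\tau_3+\tau_4$ are linearly independent. So, after a translation,
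\begin{equation}\label{eq:offsets}
r_1+r_2=r_3+r_4=r_5+r_6=0 .
\end{equation}
For small $\delta>0$ let
\[ \Omega:=B_\delta\cup\bigcup_j\{s\tau_j+tJ\tau_j:0<s<\tfrac32,\ |t|<\delta\}. \]
Define $\Omega'\subset\Omega$ in the same way, with $\frac\delta2$ and $1$ in place of $\delta$ and $\frac32$. For $j=1,3,5$ and $\frac12<s<\frac32$, identify
\[ s\tau_j+tJ\tau_j\sim(2-s)\tau_{j+1}-tJ\tau_{j+1}. \]
The quotient is a flat sphere with four holes. It contains a network $\Gamma$ of three geodesic loops of length $2$, based at the origin. After decreasing $\delta$ slightly, we cap the holes to obtain a smooth metric $g_0$ on $\SS^2$. One edge of $\Gamma$ has no straight continuation, so $\Gamma$ is not a union of closed geodesics.

Work on $M_\eps:=(\SS^2,\eps^{-2}g_0)$, with the chart $\eps^{-1}\Omega$. By \eqref{eq:offsets}, the kinks along identified ends agree. Their signs agree too, because the identification matches the sides that face their common sector. So there is a smooth $\bar u:M_\eps\to[-1,1]$ with the following properties. It equals $U$ on $B_{\delta/2\eps}$, it is within $Ce^{-c/\eps}$ of $U$ in $C^2$ on the chart, and it equals $\pm1$ outside the chart.

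\emph{Step 2: solving with a small change of metric.} Fix a closed ball $B\subset\RR^2$ that misses the six rays $\RR_{\geq0}\tau_j$, and on which $W'(U)\neq0$. By unique continuation, no nonzero element of $\cK$ vanishes on $B$. By Lemma \ref{lemm:linear}(b), for small $\gamma$ there is thus a finite-dimensional space $\cH\subset C^\infty_c(B)$ such that
\begin{equation}\label{eq:onto}
(h,\phi)\mapsto\cL_U\phi-hW'(U)\quad\text{maps }\cH\times\cX^2_\gamma\text{ onto }\cX^0_\gamma .
\end{equation}
Let $\rho$ be a Lipschitz function on $\SS^2$, positive away from the origin, which on the image of $\Omega$ equals the least value of $|z|$ over preimages. Put $r:=\rho/\eps$, and define $\cX^n$ on $M_\eps$ with the weight $e^{\gamma r}$. For small $\gamma$ we have $\|\Delta\bar u-W'(\bar u)\|_{\cX^0}\leq Ce^{-c/\eps}$, with a smaller $c>0$.

For small $\eps$, the map $(h,\phi)\mapsto\cL_{\bar u}\phi-hW'(\bar u)$ has a uniformly bounded right inverse on $\cX^0$. To see this, split $f\in\cX^0$ into its part $f_1$ on $\eps^{-1}\Omega'$ and the rest $f_2$. Solve for $f_1$ in the plane by \eqref{eq:onto}. Multiply the resulting $\phi$ by a cutoff that equals $1$ on $\eps^{-1}\Omega'$ and is supported in the chart, and push it forward to $M_\eps$. This is a bounded operation, since $r\leq|z|$ on the chart, with equality on $\eps^{-1}\Omega'$. For $f_2$, invert $\Delta-1$ on $M_\eps$, which is bounded in these norms for small $\gamma$. Then multiply by a cutoff that equals $1$ off $\eps^{-1}\Omega'$ and vanishes within $\delta/4\eps$ of $\Gamma$. Both cutoffs have derivatives $O(\eps)$, so the total error is $O(\eps)\|f\|_{\cX^0}$, and a Neumann series applies.

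The contraction mapping principle now gives $k_0>0$ with the following property. If $\eps$ is small and $\|k\|_{L^\infty}+\|kW'(\bar u)\|_{\cX^0}\leq k_0$, then
\begin{equation}\label{eq:conformal}
\Delta(\bar u+\phi)=(1+k+h)\,W'(\bar u+\phi)\quad\text{on }M_\eps
\end{equation}
has a solution $(h,\phi)\in\cH\times\cX^2$. It depends continuously on $k\in L^\infty$, and
\begin{equation}\label{eq:h}
|h|+\|\phi\|_{\cX^2}\leq C\big(e^{-c/\eps}+\|kW'(\bar u)\|_{\cX^0}\big).
\end{equation}

\emph{Step 3: one metric for the whole sequence.} Let $\eps_i\searrow0$, and let $\mathcal C$ be the set of sequences $(h_j)$ in $\cH$ with $|h_j|\leq\eps_j^j$. It is convex, and compact in the product topology. Regard $\hat h_j:=h_j(\cdot/\eps_j)$ as a function on $\SS^2$ supported in $\eps_jB$, and put $k_i:=\sum_{j\neq i}\hat h_j$.

On $M_{\eps_i}$, the terms of $k_i$ with $j>i$ are supported in a fixed ball. Those with $j<i$ are supported in the cone over $B$, where $W'(U)$ decays exponentially, and at distance at least $c\eps_{i-1}/\eps_i$ from the origin. Since $\gamma$ is small,
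\[ \|k_iW'(\bar u)\|_{\cX^0}\leq Ce^{-c\eps_{i-1}/\eps_i}+C\sum_{j>i}\eps_j^j , \]
where the first term is absent for $i=1$. Choose $\eps_1$ small and let the $\eps_i$ decrease fast enough. Then Step 2 applies with $k=k_i$ and $\eps=\eps_i$, and the right side of \eqref{eq:h} is at most $\eps_i^i$.

Sending $(h_j)$ to the resulting sequence of $h$'s is thus a continuous map of $\mathcal C$ to itself. It has a fixed point by the Schauder--Tychonoff theorem. For this fixed point set
\[ g:=\Big(1+\sum_j\hat h_j\Big)g_0 . \]
This metric is smooth, because $\|\hat h_j\|_{C^n}\leq C_n\eps_j^{j-n}$. By \eqref{eq:conformal}, the functions $u_i:=\bar u+\phi$ solve $\eps_i^2\Delta_gu_i=W'(u_i)$. As before, $|u_i|\leq1$ by the maximum principle. By \eqref{eq:h} their energies are bounded, and their limit interface is $\Gamma$ with multiplicity one. All derivatives of $g-g_0$ vanish along $\Gamma$, so its edges are still geodesics and the angles at its vertex are unchanged.

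\emph{Step 4: the index.} We must bound the index of $\int(|\nabla\varphi|^2+q\varphi^2)$ on $M_{\eps_i}$, where $q:=(1+\sum\hat h_j)W''(u_i)$. For a fixed $R_0$, we have $q\geq\frac14$ outside the $R_0$-neighborhood of $\Gamma$. Along each loop, of length $\Lambda:=2/\eps_i$, take flat coordinates $(s,y)$ in which the kink is $H(y)$. Fix a small $c_1>0$. On $\{|y|\leq c_1\min\{s,\Lambda-s\}+1\}$ we have $|q-V(y)|\leq Ce^{-\gamma r}$.

Let $\tilde r$ be a mollification of $r$ at unit scale. For $0<\eta_1<\eta_2$ small, put $\Psi_2:=e^{-\eta_2\tilde r}$ and
\[ \Psi_1:=\sum_{\text{loops}}\chi\cdot\big(1-e^{-\eta_1s}-e^{-\eta_1(\Lambda-s)}\big)H'(y). \]
Here $\chi$ is a cutoff with bounded derivatives, supported in the set above, and equal to $1$ where $|y|\leq c_1\min\{s,\Lambda-s\}$. Away from a fixed ball,
\[ (\Delta-q)\Psi_1\leq-\eta_1^2\sum_{\text{loops}}\chi\cdot\big(e^{-\eta_1s}+e^{-\eta_1(\Lambda-s)}\big)H'(y)+Ce^{-2\eta_2r}. \]
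Also $(\Delta-q)\Psi_2\leq C\Psi_2$ everywhere, and $(\Delta-q)\Psi_2\leq-\frac18\Psi_2$ outside the $R_0$-neighborhood of $\Gamma$. Inside that neighborhood, $r=\min\{s,\Lambda-s\}+O(1)$. Hence $\Psi:=\Psi_1+\Psi_2$ is positive and satisfies $(\Delta-q)\Psi\leq0$ outside a ball $B_R$, with $R$ independent of $i$. Testing this inequality with $\varphi^2/\Psi$ gives
\[ \int_{M_{\eps_i}}\big(|\nabla\varphi|^2+q\varphi^2\big)\geq\int_{B_R}\big(|\nabla\varphi|^2-C\varphi^2\big)-C\int_{\partial B_R}\varphi^2 . \]
The right side is a fixed quadratic form of finite index on $W^{1,2}(B_R)$. This yields (b).
\end{proof}

\appendix

\section{The quoted tools}

\begin{lemm}[{\cite{Modica,CGS}}]\label{lemm:modica}
Every solution $U:\RR^2\to[-1,1]$ of $\Delta U=W'(U)$ satisfies $\frac12|\nabla U|^2\leq W(U)$. If equality holds at a point where $|U|<1$, then $U(z)=H(z\cdot\nu+t)$ for a unit vector $\nu$ and some $t\in\RR$.
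\end{lemm}

\begin{lemm}[{\cite{HT}, \cite[Appendix B]{Guaraco}, \cite{AA}}]\label{lemm:HT}
Every limit interface on a closed surface is a stationary integral $1$-varifold. Such a varifold is a finite geodesic network with integer multiplicities.
\end{lemm}

\begin{lemm}[{\cite{Gui,dPKP,KLP}}]\label{lemm:four}
After a rigid motion, every four-ended solution $U$ is even in both coordinates, with $\partial_1U>0$ for $z_1>0$ and $\partial_2U<0$ for $z_2>0$. The kernel of $\cL_U$ contains no nonzero exponentially decaying function. The two sectors in which $U\to1$ have the same angle $\alpha\in(0,\pi)$, called the \emph{opening}, and every $\alpha\in(0,\pi)$ occurs.
\end{lemm}

Symmetry and monotonicity are due to Gui \cite{Gui}. Nondegeneracy and existence are proved in \cite{KLP}, for general even double-well potentials. The exponential convergence in our definition of ends is the refined asymptotics theorem of \cite{dPKP}.

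\begin{lemm}[{\cite{KM,DT}}]\label{lemm:scattering}
Let $V$ be smooth and real, with $V-1=O(e^{-|y|})$. For $0<\kappa<\frac12$, let $f_\kappa$ be the solution of $-f''+Vf=(1-\kappa^2)f$ that is asymptotic to $e^{\kappa y}$ as $y\to-\infty$. Then:
\begin{enumerate}
\item[(a)] As $y\to\infty$, $f_\kappa=A(\kappa)e^{\kappa y}+B(\kappa)e^{-\kappa y}+O(e^{(\kappa-1)y})$, and this may be differentiated.
\item[(b)] $A(\kappa)=0$ if and only if $1-\kappa^2$ is an eigenvalue of $-\partial_y^2+V$. The number of zeros of $f_\kappa$ is the number of eigenvalues below $1-\kappa^2$.
\item[(c)] $\kappa B(\kappa)$ extends holomorphically to $\{|\operatorname{Re}\kappa|<\frac12\}$. If it vanishes identically and $0$ is the only eigenvalue, then $V=1-2\sech^2(y-y_0)$ for some $y_0$.
\end{enumerate}
\end{lemm}

Part (a) and the holomorphic extension follow from the Volterra equations for the Jost solutions, which converge in this strip because $V-1$ decays exponentially. Part (b) is Sturm's theorem. On the imaginary axis $B/A$ is the reflection coefficient, so the last assertion is the classification of reflectionless potentials with one bound state.

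\end{document}
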